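# Resonance Chains in Forced Shear Flows: Non-existence of Smooth Inertial Manifolds for the Navier–Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the long-time dynamics of the two-dimensional Navier–Stokes equations cannot, in general, be reduced to a smooth, finite-dimensional invariant manifold. On rectangular tori of all but countably many large aspect ratios, we construct a steady, real-analytic, zero-mean force whose global attractor lies in no finite-dimensional, locally invariant manifold of class $C^{1,1}$. We assume no graph property, attraction rate or normal hyperbolicity for the manifold. The obstruction is an infinite chain of exact resonances at a laminar shear flow, obtained by tuning only three growth rates. The corresponding question for Lipschitz and $C^1$ manifolds is not decided here.

## 1 Introduction

Hopf [8] envisioned that the solutions of the Navier–Stokes equations settle on a finite-dimensional manifold. Foias, Sell and Temam [4] formalize this idea through the notion of an *inertial manifold*: a finite-dimensional, positively invariant, exponentially attracting manifold, at least Lipschitz, which contains the global attractor. Whether such manifolds exist for two-dimensional Navier–Stokes flows is a long-standing problem (see Robinson [14]).

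Ingimarson, Kukavica and Xu [9] have recently constructed inertial manifolds on the sphere, of class $C^{1,\alpha}$ with small $\alpha>0$. On the torus, an earlier existence proof turned out to be incorrect, as shown by Kostianko and Zelik [11]. Non-existence results of various strengths are due to Mallet-Paret, Sell and Shao [13], Romanov [15], Eden, Kalantarov and Zelik [3], and Kostianko and Zelik [11]. These authors all design the nonlinearity of their equation. In the Navier–Stokes equations, the nonlinearity is fixed.

The smoothness of the manifold matters, because normal forms and bifurcation analysis on it need at least two derivatives. Chow, Lu and Sell [1] show that resonances can destroy this smoothness (cf. also [12]). Their example is an abstract equation with eigenvalues $-2^n$, in which each mode drives the next one resonantly. The spectrum of a fluid flow offers no such doubling chain in any obvious way.

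We use instead resonances that mix growing and decaying modes, of the kind first noted by Hartman [5] (see Homburg [7] for invariant manifolds). As an illustration, consider
$$\dot x=ax,\quad \dot z_1=-\mu_1z_1,\quad \dot z_2=-\mu_2z_2,\quad \dot z=(2a-\mu_1-\mu_2)z+x^2z_1z_2, \tag{1}$$
with $a,\mu_1,\mu_2>0$. The invariant graph $z=a^{-1}x^2z_1z_2\log|x|$ is $C^{1,\alpha}$ for all $\alpha<1$, but is not $C^{1,1}$. A fourth-order resonance can therefore obstruct second-order smoothness, even if $z$ decays faster than $z_1$ and $z_2$.

Here we construct a laminar flow at which infinitely many resonances of type (1) are linked. The attractor forces finitely many directions into the tangent space of any manifold containing it. For a $C^{1,1}$ invariant manifold, each resonance then forces one more direction, and the process never stops. This gives a negative answer to the inertial manifold problem in the class $C^{1,1}$, and hence in every class $C^r$ with $r\ge2$ (Theorem 5).

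## 2 Set up

On the torus $(\mathbb R/2\pi\mathbb Z)\times(\mathbb R/2\pi L\mathbb Z)$ with coordinates $(x,y)$, we consider
$$u_t+u\cdot\nabla u+\nabla p=\Delta u+f,\qquad \nabla\cdot u=0. \tag{2}$$
Any other viscosity reduces to this case by scaling. We write $H^s$ for the Sobolev space of divergence-free, zero-mean fields, and $|\cdot|$ for the norm of $H^2$. The global attractor $\mathcal A$ is the union of all bounded complete orbits [18].

For a smooth, zero-mean profile $S(y)$, the force $f=(-S'',0)$ admits the steady flow $U=(S,0)$. The perturbation $v=u-U$ satisfies
$$\dot v=\mathcal Lv+Q(v,v). \tag{3}$$
Here $\mathcal L$ is sectorial with compact resolvent, and $Q:H^2\times H^2\to H^1$ is symmetric, bilinear, and bounded uniformly in $L\ge1$.

**Definition 1.** A submanifold $W\subset H^s$ without boundary is *locally invariant at* $U\in W$ if all solutions starting in $W$ close enough to $U$ remain in $W$ for $0\le t\le1$.

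## 3 Linear spectral geometry: Shear modes, waves and marginal layers

### 3.1 Shear modes and waves

With $\theta=y/L$, the *shear eigenspaces*
$$E_j=\operatorname{span}\{(\cos j\theta,0),(\sin j\theta,0)\},\qquad j\ge1,$$
carry the eigenvalues $-j^2/L^2$ of $\mathcal L$, whatever the profile. We identify a shear field $(\sigma(y),0)$ with $\sigma$.

The rest of the spectrum comes from *waves* $(\psi',-ik\psi)e^{ikx}$, $k\ge1$, and their conjugates. With $\Delta_k=\partial_y^2-k^2$, the operator $\mathcal L$ acts on $\psi(y)$ as $\mathcal L_k[S]=\Delta_k+K_k(S)$, where
$$K_k(S)\psi=-ik\Delta_k^{-1}(S\Delta_k\psi-S''\psi)=ik\left[S\psi+2\Delta_k^{-1}\left(k^2S\psi-(S\psi')'\right)\right]. \tag{4}$$
We write $K=K_1$. A constant $\sigma$ gives $K(\sigma)=-i\sigma$.

The last expression in (4) defines $\mathcal L_k[S]$ on $L^2$, with domain $H^2$, for any bounded $S$ on a circle or on $\mathbb R$. It also gives
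$$\|K_k(S)\psi\|_2\le C\|S\|_\infty(k\|\psi\|_2+\|\psi'\|_2).$$
By a Neumann series, spectrum with $\operatorname{Re}\lambda\ge-1/2$ occurs only for $k$ and $|\lambda|$ bounded in terms of $\|S\|_\infty$.

If $v=\sigma+w$, where $w=(w^1,w^2)$ has zero $x$-average, then
$$\sigma_t=\sigma_{yy}+\tau_y,\qquad \tau=-\langle w^1w^2\rangle_x. \tag{5}$$
For a wave $X$ with $k=1$ and $w=X+\bar X$, this stress equals $\tau[\psi]:=2\operatorname{Im}(\bar\psi\psi')$.

### 3.2 Marginal layers

A *layer* is a bounded real profile $J$ on $\mathbb R$ with limits at $\pm\infty$. Constant profiles have no spectrum in $\operatorname{Re}\lambda>-1$, so the spectrum of $\mathcal L_k[J]$ there is discrete.

**Definition 2.** A layer is *marginal* if:

(i) The spectra of all $\mathcal L_k[J]$ lie in $\operatorname{Re}\lambda<0$, except for one algebraically simple eigenvalue $\lambda\in i\mathbb R$ of $\mathcal L_1[J]$. We denote its eigenfunction by $\psi$, the corresponding wave by $X$, and its spectral projection by $\psi\,\ell(\cdot)$.

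(ii) There is a *tuning profile* $h$, vanishing at infinity, with $\operatorname{Re}\ell(K(h)\psi)\ne0$.

It is *Gaussian* if $J$ and $h$ are convolutions of a Gaussian with bounded functions that are constant near $\pm\infty$.

Let $Y=(2\lambda-\mathcal L)^{-1}Q(X,X)$, and let $Z$ be a shear field with $Z'=-\tau[\psi]$. We define
$$\gamma=\int\tau[\psi]\,dy,\qquad \kappa=\operatorname{Re}\ell(K(y)\psi),\qquad g=\operatorname{Re}\ell\left(2Q(Z,X)+2Q(\bar X,Y)\right). \tag{6}$$
These are the total stress, the response of the growth rate to a uniform shear, and the Landau coefficient. Adding a constant to $Z$ does not change $g$.

**Theorem 1. [Existence of two marginal layers]** *There exist Gaussian marginal layers $J^{\rm I}$ and $J^{\rm II}$ such that:*

*(i) $\gamma\neq0$ and $\kappa\ne0$ for $J^{\rm I}$.*

*(ii) $\gamma\ne0$ and $g>0$ for $J^{\rm II}$.*

*Proof.* Both layers are built from a viscous vortex sheet in Appendix A. ∎

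### 3.3 An array of layers on a long torus

We place copies of $J^{\rm II}$ at $\theta_n=2\pi n/51$ for $1\le n\le51$, and copies of $J^{\rm I}$ at $\theta_n=(2n+1)\pi/51$ for $n=52,53,54$. We let $y_n=L\theta_n$ and
$$a_1=\dots=a_{51}=-\delta,\quad\delta=200\pi,\qquad (a_{52},a_{53},a_{54})=\left(\tfrac12,2,\tfrac{25}2\right).$$

**Theorem 2. [Spectrum of the array]** *For $L>L_0$, there are zero-mean profiles $S_L$, analytic in $(\theta,L)$ and with each $y$-derivative bounded uniformly in $L$, such that:*

*(i) $\mathcal L_1$ has simple eigenvalues $\lambda_1,\dots,\lambda_{54}$ with $\operatorname{Re}\lambda_n=a_n/L^2$ and with distinct limits as $L\to\infty$. All other wave eigenvalues, apart from the $\bar\lambda_n$, have real parts below a negative constant independent of $L$.*

*(ii) The corresponding $X_n,\ell_n,Y_n$ decay exponentially away from $y_n$, uniformly in $L$. After translation, they converge to those of the $n$-th layer.*

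*(iii) For all but countably many $L$, no wave eigenvalue has real part $r/L^2$ with $r\in\frac12\mathbb Z\setminus\{\frac12,2,\frac{25}2\}$.*

*Proof.* See Appendix B. ∎

## 4 Nonlinear spectral geometry: Forced tangent directions

### 4.1 Directions forced by the attractor

Each copy of $J^{\rm II}$ supports a wave that decays from a finite amplitude to zero. By choosing when these 51 decays occur, we control the slowest shear modes left behind.

**Theorem 3. [Orbits of the attractor tangent to shear modes]** *Let $S=S_L$ with $L$ large. For every $j\le25$ and every unit vector $e\in E_j$, there is an orbit $u(t)\in\mathcal A$ with*
$$u(t)\to U,\qquad \frac{u(t)-U}{|u(t)-U|}\to e\qquad(t\to\infty).$$

*Proof.* See Appendix C. ∎

### 4.2 Directions forced by a resonance

Let $\mathcal L_1\psi_0=\lambda\psi_0$ with $a=\operatorname{Re}\lambda>0$, and let $X$ be the corresponding wave. Take $\sigma_i\in E_{j_i}$, set $\mu_i=j_i^2/L^2$ for $i=1,2$, and suppose that
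$$2a-\mu_1-\mu_2=-j^2/L^2 \tag{7}$$
for an integer $j\geq1$. Whenever the inverses exist, we let
$$\psi_i=(\lambda-\mu_i-\mathcal L_1)^{-1}K(\sigma_i)\psi_0,\qquad \psi_{12}=(\lambda-\mu_1-\mu_2-\mathcal L_1)^{-1}\left(K(\sigma_1)\psi_2+K(\sigma_2)\psi_1\right).$$
Let $\tau_{12}$ be the coefficient of $z_1z_2$ in $\tau[\psi_0+z_1\psi_1+z_2\psi_2+z_1z_2\psi_{12}]$, with $z_i$ real. Denoting the orthogonal projection onto $E_j$ by $\Pi$, we define the *resonant coefficient*
$$\beta(\sigma_1,\sigma_2)=\Pi\,\partial_y\tau_{12}. \tag{8}$$

**Theorem 4. [Propagation of tangent directions]** *Assume (7), and assume that no wave eigenvalue has real part $-j^2/L^2$. Assume further that no eigenvalue of $\mathcal L$ has real part equal to*
$$2a,\quad a-\mu_i,\quad 2a-\mu_i,\quad -\mu_1-\mu_2,\quad\text{or}\quad a-\mu_1-\mu_2. \tag{9}$$
*Let $W\subset H^s$, $s\ge0$, be a finite-dimensional $C^{1,1}$ manifold, locally invariant at $U$. If $T_UW$ contains $\operatorname{Re}X,\operatorname{Im}X,\sigma_1,\sigma_2$, then it also contains $\beta(\sigma_1,\sigma_2)$.*

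*Proof.* See Appendix D. ∎

## 5 Non-existence of smooth inertial manifolds

### 5.1 The resonance chain

For each $j\ge26$, choose $d\in\{\pm1,\pm2,5\}$ with $d\equiv3j \pmod 5$, and let
$$j_1=\frac{3j+4d}5,\qquad j_2=\frac{4j-3d}5.$$
These are integers satisfying
$$j_1^2+j_2^2=j^2+d^2,\qquad 14\le j_1,j_2<j. \tag{10}$$
Thus (7) holds for the unstable wave $n=n(j)\in\{52,53,54\}$ with $2a_n=d^2$.

| $j$ | 26 | 27 | 28 | 29 | 30 |
|---|---|---|---|---|---|
| $(j_1,j_2)$ | (14, 22) | (17, 21) | (16, 23) | (19, 22) | (22, 21) |
| $d^2$ | 4 | 1 | 1 | 4 | 25 |

Table 1: The first links of the chain.

We define $e_j\in E_j$ recursively by
$$e_j=\sin j(\theta-\theta_{52})\quad(j\le25),\qquad e_j=\beta(e_{j_1},e_{j_2})\quad(j\ge26), \tag{11}$$
using the wave $n(j)$ in (8).

**Lemma 1. [Nondegeneracy of the chain]** *For all but countably many $L>L_0$, every $e_j$ is defined and nonzero.*

*Proof.* See Appendix E. ∎

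### 5.2 Main result

**Theorem 5. [Non-existence of smooth invariant manifolds containing the attractor]** *For all sufficiently large $L$ outside a countable set, equation (2) with the steady, analytic, zero-mean force $f=(-S_L'',0)$ has the following properties:*

*(i) For any $s\ge0$, no finite-dimensional $C^{1,1}$ submanifold of $H^s$ contains $\mathcal A$ and is locally invariant at $U$.*

*(ii) In particular, there is no inertial manifold of class $C^{1,1}$, of any dimension. This remains true under any modification of (2) away from a neighborhood of $\mathcal A$.*

*Proof.* Exclude the countable sets of Theorem 2 and Lemma 1, and suppose that $W$ is a manifold as in (i). The unstable manifold of $U$ lies in $\mathcal A$ and is tangent to the unstable eigenspace [6]. Hence $T_UW$ contains the real and imaginary parts of $X_{52},X_{53},X_{54}$. By Theorem 3, it also contains $e_1,\dots,e_{25}$.

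For $j\ge26$, the numbers (9), multiplied by $L^2$, are
$$d^2,\quad \tfrac12d^2-j_i^2,\quad d^2-j_i^2,\quad -j^2-d^2,\quad -j^2-\tfrac12d^2.$$
None of these is minus a square, because $0<d^2\le25$, while $j_i^2$ and $j^2$ differ from any other square by at least 27. This excludes the shear eigenvalues from (9). Statement (iii) of Theorem 2 excludes the wave eigenvalues from (9), and also from the line $\operatorname{Re}\lambda=-j^2/L^2$.

Theorem 4 therefore applies to every link. By induction, $e_j\in T_UW$ for all $j$. These vectors are nonzero and mutually orthogonal, which contradicts $\dim W<\infty$. Statement (ii) follows, since an inertial manifold contains $\mathcal A$ and is positively invariant. ∎

## 6 Relevance for model reduction

When a reduced model loses smoothness through a resonance, the usual remedy is to add the resonant mode to the model. For the flows in Theorem 5, this remedy never terminates.

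Under a spectral gap assumption, Kostianko and Zelik [12] obtain $C^r$ inertial manifolds for abstract parabolic equations by altering the nonlinearity off the attractor. For our flows, any alteration that achieves this must reach into every neighborhood of $U$.

The obstruction used here does not extend below $C^{1,1}$, as example (1) shows. Our construction also selects the aspect ratio, and so it does not cover the square torus.

## 7 Conclusions

We have shown that a two-dimensional Navier–Stokes flow driven by a steady analytic force need not admit any smooth, finite-dimensional invariant manifold through its attractor. The exact shear eigenvalues $-j^2/L^2$ and identity (10) turn three tuned growth rates into infinitely many resonances. Subcritical layers supply the orbits of the attractor that start the chain. Excluding Lipschitz or $C^1$ inertial manifolds would require a different obstruction.

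## Appendix A. Existence of marginal layers

### A.1 Superposition of distant layers

We first adapt the standard partition-of-unity parametrix to (4).

**Lemma 2.** *Let $S_N$ be uniformly bounded profiles on $\mathbb R$, or on circles of diverging length. Let $y_{N,i}$ be finitely many centers with diverging mutual distances. Suppose that $S_N(y_{N,i}+\cdot)$ converges in $L^2_{\rm loc}$ to a layer $J_i$. Suppose also that translates of $S_N$ by points receding from all centers have subsequences converging in $L^2_{\rm loc}$ to constants. Fix $k$ and a compact set $\Gamma\subset\{\operatorname{Re}\lambda>-1\}$ avoiding the spectra of the $\mathcal L_k[J_i]$. Then:*

*(i) For large $N$, the resolvents of $\mathcal L_k[S_N]$ on $\Gamma$ are uniformly bounded from $L^2$ to $H^2$. This persists under conjugation by $e^\phi$ if $|\phi'|+|\phi''|$ is uniformly small. After translation by $y_{N,i}$, the resolvents converge strongly to those of $\mathcal L_k[J_i]$.*

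*(ii) If $\Gamma$ is a closed contour, its Riesz projection differs from the sum of the translated projections of the $J_i$ by $o(1)$ in the $L^2\to H^2$ norm.*

*Proof.* Take cutoffs with $\sum\chi_m^2=1$, bounded overlap, supports of length $O(l)$ and derivatives $O(1/l)$. Let each center have its own cutoff, equal to one within distance $l$ of it. Assign to that cutoff the translated $J_i$ as a model profile. Assign to every other cutoff a constant model, the average of $S_N$ on its support.

On each support, $S_N$ differs from its model by a quantity that tends to zero in the uniformly local $L^2$ norm, as $N\to\infty$ and then $l\to\infty$. By (4), this norm controls $K_k:H^2\to L^2$.

Let $R_m$ be the model resolvents, and set $G=\sum\chi_mR_m\chi_m$. The commutators with the cutoffs are $O(1/l)$ in the square-summed sense, because $\Delta_k^{-1}$ has an exponentially decaying kernel. For the same reason, periodization adds only an $o(1)$ error. Hence $G$ is a left and right inverse of $\lambda-\mathcal L_k[S_N]$ up to errors of vanishing norm. The resolvent therefore exists and equals $G+o(1)$.

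Conjugation by $e^\phi$ is a small perturbation from $H^2$ to $L^2$, which completes (i). Integrating $G$ along $\Gamma$ gives (ii), since the constant models contribute nothing. ∎

Suppose that $\Gamma$ encloses a single simple eigenvalue of a single $J_i$. The projection then has rank one. Choosing $\phi$ proportional to a smoothed distance from $y_{N,i}$, with either sign, shows that both of its factors decay exponentially, uniformly in $N$. The same holds for $Y$ when $2\lambda$ avoids the spectra of the $\mathcal L_2[J_i]$. Consequently, the quantities (6) and the first variations of the eigenvalue converge.

### A.2 The vortex sheet

The stability of $J=R\operatorname{sign}y$ is a classical problem, solved by Tatsumi and Gotoh [17] and Drazin [2]. We recall the calculation, because we also need $\gamma$ and $\kappa$.

Let $k=1$, $\operatorname{Re}\lambda>-1$, and $q_\pm=\sqrt{1+\lambda\pm iR}$ with positive real parts. A decaying eigenfunction satisfies $(\partial_y\pm1)(\partial_y\pm q_\pm)\psi=0$ for $\pm y>0$. By (4), the functions
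$$\psi,\quad\psi',\quad\psi''+iJ\psi,\quad\psi'''-iJ\psi'$$
are continuous at zero. With $s=q_++q_-$ and $d=q_+-q_-$, so that $sd=2iR$, these conditions read
$$(2+s)\psi'(0)=d(s-1)\psi(0),\qquad d\,\psi'(0)+\left(s+\tfrac12(s^2+d^2)\right)\psi(0)=0.$$
They have a nonzero solution exactly when $3d^2+(2+s)^2=0$. Since $\operatorname{Re}s>0$, this gives
$$s(s+2)=2\sqrt3R,\qquad\lambda=\tfrac16(s-4)(s+2).$$

We fix $R=4\sqrt3$, so that $s=4$, $\lambda=0$ and $\partial_R\lambda=\sqrt3/5$. By scaling, wave number $k$ corresponds to replacing $R$ by $R/k$ and multiplying $\lambda$ by $k^2$. All $k\ge2$ are therefore stable.

Let $q=2+i\sqrt3$. The eigenfunction, and the solution of the transposed equation $\Delta_1^2\varphi=i(J\Delta_1\varphi+2J'\varphi')$, are given for $y>0$ by
$$\psi=2e^{-y}-e^{-qy},\qquad\varphi=\left(1-\tfrac i{\sqrt3}\right)e^{-y}+\tfrac i{\sqrt3}e^{-qy}.$$
Both are invariant under $\Theta\psi(y)=\overline{\psi(-y)}$. Direct integration gives
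$$\int\varphi\Delta_1\psi=-\frac{20}7,\qquad -i\int y\varphi\Delta_1\psi=-\frac{8\sqrt3}{49},\qquad\int\tau[\psi]=\frac1{\sqrt3}.$$
The first integral shows that the eigenvalue is algebraically simple, with $\ell(\cdot)=-\frac7{20}\int\varphi\Delta_1(\cdot)$. Thus
$$\gamma=\gamma_0:=1/\sqrt3,\qquad\kappa=2\sqrt3/35.$$

Let $h_1$ and $h_2$ be the restrictions of $\operatorname{sign}y$ and $1$ to a long symmetric interval. Their first variations $\ell(K(h_i)\psi)$ are close to $\sqrt3/5$ and $-i$, and hence are independent over $\mathbb R$. In particular, the sheet is marginal.

### A.3 A subcritical pair of sheets

Consider the odd profile that jumps from $-R$ to $R$ at both $y=-D$ and $y=D$, is linear in between, and is constant outside. With $H_p=p_1h_1+p_2h_2$, add to it the odd perturbation $H_p(y-D)-H_p(-y-D)$.

For large $D$ and small $p$, Lemma 2 gives a two-dimensional spectral subspace of $\mathcal L_1$ for the eigenvalues near zero. All other spectrum is uniformly stable. We use the projections of $\psi(\cdot-D)$ and $\psi(\cdot+D)$ as a basis. Since $\Theta$ commutes with $\mathcal L_1$ and exchanges these vectors, the restricted operator is
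$$M(p)=\begin{pmatrix}\alpha&\rho\\ \bar\rho&\bar\alpha\end{pmatrix}.$$
As $D\to\infty$, we have $\rho\to0$, while $\alpha$ tends to the eigenvalue of $J+H_p$. The proof of Lemma 2 also applies to small complex $p$, so this convergence is $C^1$ by Cauchy's estimates. Hence $p\mapsto\alpha$ is a diffeomorphism on a fixed neighborhood of zero, with a unique zero $p_D$.

**The coupling can be made nonzero.** We claim that $\rho(p_D)\ne0$ after an arbitrarily small, odd, compactly supported change of the profile. Suppose that $M(p_D)=0$. By the implicit function theorem, it suffices to find an odd variation of $M$ outside the real span of $\partial_{p_1}M$ and $\partial_{p_2}M$. These two matrices are close to a basis of the diagonal matrices. The determinant is therefore a nondegenerate quadratic form on their complex span.

The kernels of the equation and of its transpose are now both two-dimensional. On the far right, each is thus spanned by $e^{-y}$ and $e^{-qy}$. In these bases, and up to fixed invertible factors, the variation of $M$ along $h$ is the matrix of the form
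$$\int h\,(\psi\varphi''+2\psi'\varphi'+\psi\varphi)\,dy .$$
For odd $h$ supported far out, this matrix equals $\int_0^\infty h(y)n(y)\,dy$. Here $n$ is a matrix combination of the five independent functions $e^{-2y}$, $e^{-(1+q)y}$, $e^{-2qy}$, $e^{-(1+\bar q)y}$ and $e^{-2\bar qy}$. The coefficients of the second and third are
$$N_1=\begin{pmatrix}0&(1+q)^2\\2(1+q)&0\end{pmatrix},\qquad N_2=\begin{pmatrix}0&0\\0&3q^2+1\end{pmatrix}.$$
Both lie in the complex span of the variations. The determinant is degenerate on the plane spanned by $N_1$ and $N_2$. The variations therefore span more than two dimensions, which proves the claim.

**The Landau coefficient.** Fix an angle $\omega$ with $\cos\omega<0$. Brouwer's theorem gives a parameter $p$, tending to zero as $D\to\infty$, with $\alpha(p)=|\rho(p)|e^{i\omega}$. Here $\rho(p)\ne0$, since otherwise $p=p_D$.

The eigenvalues of $M$ are now $0$ and $2|\rho|\cos\omega<0$. The null vector can be written as $(r_+,r_-)$ with $|r_\pm|=1$. Its spectral projection $I-M/\operatorname{tr}M$ is bounded independently of $D$, with diagonal entries $\frac12(1\mp i\tan\omega)$. Since $\partial_{p_1}M$ tends to a nonzero real multiple of the identity, the layer is marginal.

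As $D\to\infty$, its eigenfunction is $r_+\psi(\cdot-D)+r_-\psi(\cdot+D)+o(1)$ in $H^2$. Thus $\gamma\to2\gamma_0$. By Lemma 2, $Y$ is asymptotic to the sum of the translated single-sheet fields, with coefficients $r_\pm^2$.

Choose $Z$ odd. Near $\pm D$, it tends to the odd single-sheet field plus the constant $\mp\gamma_0/2$. Let $g_0$ be the single-sheet value of the last expression in (6), before taking the real part. Using $K(\mp\gamma_0/2)=\pm i\gamma_0/2$, we obtain
$$g\to\operatorname{Re}\sum_\pm\tfrac12(1\mp i\tan\omega)\left(g_0\pm\tfrac i2\gamma_0\right)=\operatorname{Re}g_0+\tfrac12\gamma_0\tan\omega .$$
Taking first $\tan\omega$ and then $D$ large gives $g>0$.

### A.4 Proof of Theorem 1

Convolve the layers of A.2 and A.3, and their tuning profiles, with a narrow Gaussian. By Lemma 2 with one center, the simple eigenvalue, the stability of the remaining spectrum, and the required properties of $\gamma,\kappa,g$ all persist. Adding a small multiple of the smoothed tuning profile restores $\operatorname{Re}\lambda=0$. ∎

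## Appendix B. Proof of Theorem 2

Let $J_n,h_n$ be the layer and tuning profile assigned to $y_n$. For $p\in\mathbb R^{54}$, define a zero-mean profile by
$$S'(y)=\sum_{n=1}^{54}\sum_{m\in\mathbb Z}(J_n+p_nh_n)'(y-y_n-2\pi Lm)+L^{-1}b(y/L).$$
Here $b$ is a trigonometric polynomial whose mean cancels the sum of the jumps of the $J_n$.

As $L\to\infty$, we have $S(y_n+\cdot)\to J_n+p_nh_n+c_n$. We choose the mean-free part of $b$ so that the marginal eigenvalues, shifted by $-ic_n$, are all distinct. Away from the centers $S'\to0$, so Lemma 2 applies.

The real parts of the 54 eigenvalues converge, in $C^1$ with respect to $p$, to a map that vanishes at zero and has an invertible diagonal derivative there. For all large $L$, the equations $\operatorname{Re}\lambda_n=a_n/L^2$ thus have a unique small solution $p(L)$, and $p(L)\to0$. Statements (i) and (ii) follow from Lemma 2.

By Poisson summation, the Fourier coefficients of $S$ in $\theta$ involve the Fourier transforms of $(J_n+p_nh_n)'$ at the points $m/L$. Each transform is a Gaussian times an entire function of exponential type. Hence $S$ is analytic in $(\theta,L,p)$.

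On the fixed $\theta$-circle, the $\mathcal L_k$ then form analytic families with compact resolvent [10]. It follows that $p(L)$ and $\lambda_n(L)$ are analytic. So are the eigenfunctions, normalized by their values at a suitable fixed offset from $y_n$.

For (iii), fix $k$ and $r$. Consider the set of $L>L_0$ for which two eigenvalues of $\mathcal L_k$, possibly equal, satisfy $\lambda+\bar\lambda'=2r/L^2$. Locally, only a finite isolated group of eigenvalues can contribute. The product of $\lambda+\bar\lambda'-2r/L^2$ over all pairs in this group is analytic in $L$.

The set is therefore either discrete or the whole interval. By (i), it omits all sufficiently large $L$, so it is discrete. Taking the union over $k$ and $r$ proves (iii). ∎

## Appendix C. Proof of Theorem 3

### C.1 Amplitude equations

Let $\varepsilon=1/L$ and $T=\varepsilon^2t$. Scale the eigenfunction of $J^{\rm II}$ so that $g=\delta$. Let $\tau_n$ be the stress of $X_n+\bar X_n$, and let $Z_n$ be the zero-mean solution of $Z_n''=-\tau_n'$. Then $Z_n$ is bounded in $L^\infty$, and $Z_n'$ in $H^1\cap W^{1,1}$, uniformly in $L$.

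We introduce coordinates $(A,r,\zeta)$ by
$$w=\sum_n\left(A_nX_n+A_n^2Y_n+\text{c.c.}\right)+r,\qquad \ell_n(r)=0,\qquad\sigma=\sum_n|A_n|^2Z_n+\zeta .$$
With $N$ denoting the wave part of $Q(v,v)$, equation (3) becomes
$$\begin{aligned}\dot A_n&=\lambda_nA_n+\ell_n(N),\\ \dot r&=\mathcal Lr+N-\sum_n\left[\ell_n(N)X_n+A_n^2Q(X_n,X_n)+2A_n\ell_n(N)Y_n+\text{c.c.}\right],\\ \dot\zeta&=\zeta_{yy}-\sum_n2\operatorname{Re}\left[\bar A_n(\lambda_nA_n+\ell_n(N))\right]Z_n+\partial_y\Big(\tau-\sum_n|A_n|^2\tau_n\Big).\end{aligned} \tag{12}$$

Set $m(T)=\min(1,e^{-626T})$, noting that $25^2<626<\delta$. Consider continuous trajectories on $\mathbb R$ satisfying
$$|A_n|\le C_0\varepsilon m\ \ (n\le51),\quad|A_n|\le\eta\varepsilon m\ \ (n>51),\quad|r|\le\varepsilon^{5/2}m,\quad\|\zeta_y\|_{H^1}\le\varepsilon^{9/4}, \tag{13}$$
with $C_0$ and $\eta\le1$ to be chosen. All estimates below are uniform on this set as $L\to\infty$. Products of fields localized at different centers are exponentially small in $L$.

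**The equation for $r$.** We have $\|\zeta\|_\infty\le CL^{1/2}\|\zeta_y\|_2\le C\varepsilon^{7/4}$, and
$$\|Q(\sigma,w)\|_{H^1}\le C(\|\sigma\|_\infty+\|\sigma'\|_{H^1})|w|.$$
The terms $A_n^2Q(X_n,X_n)$ cancel in (12), so the source of $r$ is $O(\varepsilon^{11/4}m)$ in $H^1$.

On real wave fields annihilated by all $\ell_n$, we have $\|e^{t\mathcal L}\|_{H^1\to H^2}\le Ct^{-1/2}e^{-ct}$ uniformly in $L$. For $t\le1$, this is parabolic smoothing. For $t\geq1$, it follows by contour integration from the resolvent bounds of Section 3.1 and Lemma 2, combined with smoothing. The bounded response to the source is therefore $O(\varepsilon^{11/4}m)$.

**The equations for $A_n$.** We split off the constant $\sigma(y_n)$ from $\sigma$. We have $|\zeta(y)-\zeta(y_n)|\le\varepsilon^{9/4}|y-y_n|^{1/2}$. For $n'\ne n$, the bounded function $Z_{n'}-Z_{n'}(y_n)$ tends to zero near $y_n$. Localization then gives
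$$\ell_n(N)=\left(g_n|A_n|^2-i\sigma(y_n)\right)A_n+o(\varepsilon^3)\,m, \tag{14}$$
where the $g_n$ are bounded and $\operatorname{Re}g_n\to\delta$ for $n\le51$.

**The equation for $\zeta$.** By (14), the coefficients of $Z_n$ in (12) are $O(\varepsilon^4)$. Also, $\tau-\sum|A_n|^2\tau_n=O(\varepsilon^{7/2}m^2)$ in $H^2\cap L^1$. For zero-mean $F$ and arbitrary $G$,
$$\|e^{t\partial_y^2}F\|_{H^1}\le Ct^{-1/4}e^{-\varepsilon^2t/2}\|F\|_{W^{1,1}},\qquad\|\partial_y^2e^{t\partial_y^2}G\|_{H^1}\le Ct^{-1/2}e^{-\varepsilon^2t/2}\|G\|_{H^2}.$$
The bounded response therefore satisfies $\|\zeta_y\|_{H^1}=O(\varepsilon^{5/2})$.

### C.2 Construction of the orbits

Given a trajectory satisfying (13), we define new $r$ and $\zeta$ as the bounded responses above. In terms of $B_n=A_n/\varepsilon$, the remaining equations are
$$\frac{dB_n}{dT}=\begin{cases}(-\delta+\delta|B_n|^2+i\Omega_n)B_n+R_n,&n\le51,\\(a_n+i\Omega_n)B_n+R_n,&n>51.\end{cases}$$
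We evaluate the real functions $\Omega_n$ and the remainders $R_n$ on the given trajectory. The remainders are $o(1)m$ for $n\le51$, and $(o(1)+O(\eta^3))m$ otherwise.

For $n>51$, we integrate backward from $T=\infty$. If $\eta=\eta(L)$ tends to zero slowly enough, this gives $|B_n|\le\eta m$.

For $n\le51$, let $b_0(T)=(1+e^{2\delta T})^{-1/2}$. We solve with $B_n(0)=b_0(-s_n)$, for time shifts $|s_n|\le1$. In the equation for $|B_n|$, the value one attracts in backward time. The value zero attracts in forward time, at the rate $\delta>626$. Gronwall's inequality gives
$$|B_n(T)|=b_0(T-s_n)+o(1)m(T).$$
This fixes $C_0$, and shows that the new trajectory satisfies (13).

For the new trajectory and $1\le j\le25$, define
$$z_j=\varepsilon^{-2}\int_{\mathbb R}e^{j^2T}\hat\tau_j(T)\,dT,\qquad\hat\tau_j=\int\tau e^{-ij\theta}dy .$$
Then $z=\Xi(s)+o(1)$, where
$$\Xi_j(s)=\gamma\left(\int_{\mathbb R}e^{j^2T}b_0^2\,dT\right)\sum_{n=1}^{51}e^{j^2s_n}e^{-2\pi ijn/51}.$$
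We have $\Xi(0)=0$. By discrete Fourier inversion, $\Xi$ is a local diffeomorphism from $\{\sum s_n=0\}$ to $\mathbb C^{25}$. For any $z^*$ in a fixed small ball, we update the shifts by
$$s\mapsto\Xi^{-1}\left(z^*-z+\Xi(s)\right).$$

This defines a self-map of the product of the convex set (13) with a small closed ball of shifts. It is continuous for locally uniform convergence in time, by dominated convergence. For fixed $L$, its image is relatively compact by parabolic smoothing and the Arzelà–Ascoli theorem. The Schauder–Tychonoff theorem gives a fixed point. This is a bounded complete solution of (3), and hence an orbit in $\mathcal A$, with $z=z^*$.

By (5), the $j$-th Fourier coefficient of $\sigma$ is a fixed nonzero multiple of
$$e^{-j^2T}\int_{-\infty}^Te^{j^2T'}\hat\tau_j\,dT'=\varepsilon^2z_je^{-j^2T}+O(e^{-1252T}),\qquad j\le25 .$$
The higher shear modes are $O(e^{-26^2T})$, and $w=O(e^{-626T})$. Choosing $z^*$ with only its $j$-th entry nonzero, and with the appropriate phase, gives any prescribed limiting direction in $E_j$. ∎

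## Appendix D. Proof of Theorem 4

We take a fourth difference of sixteen solutions in $W$ that spend a long time $T$ near $U$. These solutions are selected by boundary conditions at both ends of the passage, in the manner of Shilnikov [16]. At each end, only two derivatives of $W$ will be needed.

### D.1 Preliminaries

Place $U$ at the origin and let $\mathcal E=T_0W$. The time-one map is smooth from $H^s$ to every $H^{s'}$ [6, 19], and its derivative $e^{\mathcal L}$ is injective. It therefore restricts to a local $C^{1,1}$ diffeomorphism of $W$. Thus a small piece of $W$ is a $C^{1,1}$ submanifold of $H^2$, and solutions remain in this piece as long as they are small.

The space $\mathcal E$ is invariant under $\mathcal L$, and hence under all its spectral projections. Choose a projection $P$ onto $\mathcal E$ that involves finitely many Fourier coefficients. Locally, $W$ is given by $(\mathrm{Id}-P)v=G(v)$, where $G$ depends only on $Pv$, is $C^{1,1}$, and satisfies $G(0)=0$ and $DG(0)=0$. The reduced vector field for $Pv$ is also $C^{1,1}$.

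Define weights and linear solutions by
$$m_i=e^{-\mu_it},\quad p_i=m_i\sigma_i\quad(i=1,2),\qquad m_3=m_4=e^{a(t-T)},\quad p_3=p_4=2\operatorname{Re}\left(e^{\lambda(t-T)}X\right).$$
For $I\subset I_*=\{1,2,3,4\}$, let $m_I=\prod_{i\in I}m_i$, and let $\eta_I$ be its exponential rate. For $|I|=2,3$, these rates are the numbers (9). There is then a unique solution $p_I=O(m_I)$ on $\mathbb R$ of
$$\dot p_I=\mathcal Lp_I+F_I,\qquad F_I=\sum_{R\sqcup R'=I}Q(p_R,p_{R'}),$$
with $R,R'$ nonempty.

In $F_{I_*}$, only partitions separating 3 from 4 have nonzero $x$-average, because shear fields do not interact with each other. Comparison with (8) gives
$$\Pi F_{I_*}=2m_{I_*}\beta. \tag{15}$$

Let $P^+$ and $P^-$ be the spectral projections for $\operatorname{Re}\lambda>\eta_I$ and $\operatorname{Re}\lambda\le\eta_I$. Let $\pi^\pm$ be $P^\pm$ followed by orthogonal projection onto $P^\pm\mathcal E$. Then $|P^\pm d|\le|\pi^\pm d|+C\operatorname{dist}(d,\mathcal E)$.

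Write $\|d\|_I=\sup_{[0,T]}|d|/m_I$. By variation of constants, any solution of $\dot d=\mathcal Ld+F$ with
$$\pi^-d(0)=0,\qquad\pi^+d(T)=0 \tag{16}$$
satisfies, for $|I|\geq2$,
$$\|d\|_I\le C\left[\sum_{t\in\{0,T\}}\frac{\operatorname{dist}(d(t),\mathcal E)}{m_I(t)}+\sup_{[0,T]}\frac{\|F\|_{H^1}}{m_I}+\int_0^T\frac{|\Pi F|}{m_I}dt\right]. \tag{17}$$
The integral is present only for $I=I_*$, when $E_j$ is the spectral subspace on the line $\operatorname{Re}\lambda=\eta_I$.

Below, $\varepsilon$ is a small amplitude, and constants are independent of $\varepsilon$ and $T$. We set $\chi(t)=e^{-ct}+e^{-c(T-t)}$ with $c>0$ small.

### D.2 Construction of the sixteen solutions

We apply the Lyapunov–Perron method to the reduced equation, with a decay rate slightly faster than that of $p_i$. This gives solutions $d_i$ in $W$ with
$$|d_i-\varepsilon p_i|\le C\varepsilon^2\chi m_i\quad\text{on }[0,T].$$
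Here $d_1,d_2$ are fixed forward solutions, and $d_3=d_4$ is a fixed backward solution shifted by $T$.

We now construct $d_I$ by induction on $|I|\ge2$. We require (16), and we require $v_I=\sum_{\emptyset\ne R\subset I}d_R$ to be a solution in $W$. Then
$$\dot d_I=\mathcal Ld_I+\sum_{R\cup R'=I}Q(d_R,d_{R'}). \tag{18}$$

Let $\Lambda=1$ for $I\ne I_*$, and $\Lambda=1+T$ for $I=I_*$. Assume a priori that $\|d_I\|_I\le\varepsilon\Lambda$. Then $|d_I|\le C\varepsilon\chi$; for $I_*$, this uses the fact that $m_{I_*}$ is exponentially small in $T$. We claim that
$$\operatorname{dist}(d_I(t),\mathcal E)\le C\varepsilon^2m_I(t)+C\varepsilon|d_I(t)|,\qquad t\in\{0,T\}. \tag{19}$$

Indeed, with $v_\emptyset=0$,
$$(\mathrm{Id}-P)d_I=\sum_{R\subset I}(-1)^{|I\setminus R|}G(v_R).$$
At $t=0$, group this sum into differences over the labels in $I\cap\{3,4\}$. These differences have order at most two. For arguments of size $O(\varepsilon)$, we have
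$$|G(v)|\le C\varepsilon^2,\qquad |G(v+\xi)-G(v)|\le C\varepsilon|\xi|,$$
$$|G(v+\xi+\xi'+\xi'')-G(v+\xi)-G(v+\xi')+G(v)|\le C|\xi||\xi'|+C\varepsilon|\xi''|.$$
In a first difference, $|\xi|\le C\varepsilon e^{-aT}+|d_I|$. In a second difference, $|\xi|,|\xi'|\le C\varepsilon e^{-aT}$ and $|\xi''|\le C\varepsilon e^{-2aT}+|d_I|$. This proves (19) at $t=0$. At $t=T$, use the labels in $I\cap\{1,2\}$ instead.

The source in (18) is bounded by $C(\varepsilon^2+\varepsilon\chi\|d_I\|_I)m_I$, and $\int_0^T\chi\le C$. Thus (17) and (19) improve the a priori bound to
$$\|d_I\|_I\le C\varepsilon^2\Lambda. \tag{20}$$

Existence follows by continuation in $T$. Conditions (16) are $\dim\mathcal E$ equations for $v_I(0)\in W$. At $T=0$, the inverse function theorem solves them with $d_I=O(\varepsilon^2)$.

A variational solution $\xi$ tangent to $W$ along $v_I$ satisfies $\operatorname{dist}(\xi,\mathcal E)\le C\varepsilon|\xi|$. If it also satisfies (16), then (17) gives $\|\xi\|_I\le C\varepsilon\|\xi\|_I$, so $\xi=0$. The solution therefore continues locally in $T$. By (20) and the finite dimension of $W$, it continues to all $T$.

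For $I\ne I_*$, induction also gives
$$|d_I-\varepsilon^{|I|}p_I|\le C\chi m_I. \tag{21}$$
Indeed, overlapping pairs in (18) carry the extra factor $m_{R\cap R'}\le\chi$. The difference in (21) thus has source $O(\chi m_I)$ and end values $O(m_I)$. The exponential dichotomy at rate $\eta_I$ gives the bound.

### D.3 The secular term

Let $d=d_{I_*}$, $m=m_{I_*}$ and $\|d\|=\|d\|_{I_*}$. By (18) and (21),
$$\dot d=\mathcal Ld+\varepsilon^4F_{I_*}+O\left((1+\varepsilon\|d\|)\chi m\right).$$
Hence (17) and (19) give $\|d\|\le C(1+\varepsilon^4T)$. Applying $\Pi$ and integrating with (15), we obtain
$$\frac{\Pi d(T)}{m(T)}-\frac{\Pi d(0)}{m(0)}=2\varepsilon^4T\beta+O(1+\varepsilon^5T).$$
Since $\Pi\mathcal E\subset\mathcal E$, estimate (19) places the left-hand side within $C(1+\varepsilon^5T)$ of $\mathcal E$. Dividing by $\varepsilon^4T$ and letting $T\to\infty$ gives $\operatorname{dist}(\beta,\mathcal E)\le C\varepsilon$. As $\varepsilon$ is arbitrarily small, $\beta\in\mathcal E$. ∎

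## Appendix E. Proof of Lemma 1

We prove two properties by induction on $j$. First, $e_j$ is meromorphic in $L$ along $(L_0,\infty)$. Second, as $L\to\infty$, it tends to a nonzero multiple $s_j(\theta)$ of $\sin j(\theta-\theta_{n'})$ for some $n'\in\{52,53,54\}$. Both hold for $j\le25$.

Fix $j\ge26$ and $n=n(j)$, and let $\sigma_i=e_{j_i}$. For fixed $r>0$, Lemma 2 gives
$$(\lambda_n-r/L^2-\mathcal L_1)^{-1}=-\frac{L^2}r\,\psi_0\,\ell_n(\cdot)+O(1) \tag{22}$$
as operators from $L^2$ to $H^2$. The inverses defining (8) thus exist for large $L$, and are meromorphic by the analytic Fredholm theorem. Complex conjugation preserves meromorphy along the real axis. Hence $e_j$ is meromorphic.

Subtracting constants from $\sigma_1,\sigma_2$ multiplies $\psi_0+z_1\psi_1+z_2\psi_2+z_1z_2\psi_{12}$, modulo $z_1^2$ and $z_2^2$, by $e^{i(c_1z_1+c_2z_2)}$ with real $c_i$. This leaves $\tau_{12}$ unchanged. We may therefore replace $\sigma_i$ by $\sigma_i-\sigma_i(y_n)$.

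Let $\hat\kappa=\ell(K(y)\psi)$ for the layer $J^{\rm I}$. Localization then gives
$$\|K(\sigma_i)\psi_0\|_2=O(1/L),\qquad L\,\ell_n(K(\sigma_i)\psi_0)\to\hat\kappa\,s_{j_i}'(\theta_n).$$
Set $u_i=-\hat\kappa\,s'_{j_i}(\theta_n)/j_i^2$. Using (22) twice, we find
$$\psi_i=L(u_i+o(1))\psi_0+O(1/L),\qquad\psi_{12}=L^2(u_1u_2+o(1))\psi_0+O(1).$$
Consequently,
$$L^{-2}\tau_{12}=4\operatorname{Re}u_1\operatorname{Re}u_2\,\tau[\psi_0]+o(1)\quad\text{in }L^1 .$$
The stress $\tau[\psi_0]$ concentrates at $\theta=\theta_n$, and its $y$-integral tends to $\gamma$. Therefore
$$e_j\to-\frac{4\gamma\kappa^2j}{\pi j_1^2j_2^2}\,s'_{j_1}(\theta_n)\,s'_{j_2}(\theta_n)\,\sin j(\theta-\theta_n).$$

Each $s'_{j_i}(\theta_n)$ is a nonzero multiple of $\cos(2\pi m/51)$ for an integer $m$. This cosine is nonzero because 51 is odd. Since $\gamma\kappa\ne0$, the induction is complete.

Each $e_j$ thus has only a discrete set of zeros and singularities in $L$. The union of these sets is countable. ∎
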